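\documentclass[12pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Cl}{\mathcal{C}(N,s,\epsilon,\eta)}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bz}{{\bf z}}
\newcommand{\be}{{\bf e}}
\newcommand{\bff}{{\bf f}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

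\title{Sparse Top Eigenvectors in One Pass, Optimal Memory, and Polynomial Time?\\ Not If Planted Clique Is Hard!}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the memory needed to approximate a nearly $s$-sparse top eigenvector of a positive semidefinite $N\times N$ matrix $A$, with spectral gap at least $\epsilon\|A\|_F$, in one pass over its entries. With the whole matrix in hand this is just an eigendecomposition. In one pass and with unlimited time, about $s/\epsilon^2$ bits suffice. We prove that, under the planted clique conjecture and for $s\le 1/\epsilon^2$, every \emph{polynomial-time} one-pass algorithm needs about $\min\{s^2/\epsilon^2,\,1/\epsilon^4\}$ bits, and that these exponents are attained. In particular, there are parameters for which $N^{3/2+o(1)}$ bits determine the answer, while an efficient algorithm must keep $N^{2-o(1)}$ bits. The lower bound covers arbitrary nonlinear algorithms and holds even when the entries arrive row by row. It shows that $MAM^*$ sketches have essentially optimal size among efficient methods when $1/\epsilon\le s\le1/\epsilon^2$. The proof rests on an unconditional theorem stating that a small-memory pass cannot distinguish random matrices joined by a moment-preserving path.
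\end{abstract}

\section{Introduction}

When a matrix is too large to store, its leading eigenvectors have to be computed from a summary formed while its entries go by. If these eigenvectors are sparse, as in sparse Principal Component Analysis (PCA), one may hope for a summary not much larger than the answer. Boahen, Brugiapaglia, Chou, Iwen and Krahmer \cite{MAM} pursued this goal with the $MAM^*$ method. It forms a sketch $MAM^*$ of size $m\times m$ and treats the eigenvectors of the sketch as compressive measurements of those of $A$. For approximate rank $r$, sparsity $s$ and constant accuracy, their two sketches have about $\max\{s,r\}^2$ and $\max\{s,r\}^4$ entries, the larger one allowing faster recovery. This leaves two basic questions. How small can the summary be? Does efficient recovery force it to be larger?

In this paper we show that efficiency does force a polynomially larger summary, and we determine the exponent of the loss, assuming the planted clique conjecture. We first discuss earlier work, then explain the idea, and then state the results.

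\subsection{Literature Review and Motivation}

Bilinear sketches for eigenvalues were studied by Andoni and Nguyen \cite{AN}. Swartworth and Woodruff \cite{SW} proved that $\Theta(1/\epsilon^4)$ linear measurements are necessary and sufficient for estimating eigenvalues to within $\epsilon\|A\|_F$. Woodruff and Yasuda \cite{WY} showed that sparsity can bypass bounds of this kind. For example, they recover an $s$-sparse spike in an $n\times n$ Gaussian matrix from about $ns$ measurements, by an exponential-time search. For sparse low-rank approximation with relative error, their memory bound is linear in $s$ in exponential time and quadratic in $s$ in polynomial time. Their hardness result concerns a problem which is intractable even with the whole matrix available, so it does not show that speed costs memory.

Reductions from planted clique give evidence that efficient algorithms for sparse PCA and related problems need more \emph{samples}, or a stronger signal, than inefficient ones \cite{BR,MaWu,BBH}. There the observations are prescribed and the hard instances remain hard with unlimited memory. In our problem every valid input is easy, and the algorithm chooses what to record. This freedom matters. Standard convex programs need quadratically many generic measurements to recover sparse low-rank matrices \cite{Oymak}, but a different measurement design removes the loss \cite{BahR}. For algorithms restricted to nonadaptive edge queries, Mardia, Verchand and Wein \cite{MVW} give low-degree evidence of a gap in the number of queries needed to detect a clique.

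The streaming lower bounds for PCA that we know of, such as \cite{PX,GHPS}, apply regardless of running time. They therefore cannot exceed the memory used by exhaustive search. Tradeoffs between communication and computation were established by Harsha, Ishai, Kilian, Nissim and Venkatesh \cite{HIKNV} for functions constructed for that purpose. We are not aware of an earlier separation of this type, against all one-pass algorithms, for a natural problem in linear algebra.

The closest work in technique is Yang's lower bound for sketching Schatten norms \cite{Yang}. It combines a moment-preserving path of spectra, Gaussian smoothing and repeated integration by parts. We use the same three ingredients. Yang treats linear sketches, and then streams of additive updates by means of linearization theorems. Our comparison theorem applies directly to arbitrary messages among a constant number of parties. This is what allows each entry of the matrix to appear only once.

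\subsection{The Idea of the Reduction}

Consider $Y=\theta\bw\bw^\top+G$, where $\bw\in\R^n$ is a unit vector with about $\sqrt n$ nonzero entries, $G$ is symmetric Gaussian noise, and $\theta$ is smaller than $\sqrt n$ by a small power of $n$. Finding $\bw$ is as hard as detecting a planted clique. An eigenvector algorithm seems useless here, since $G$ has eigenvalues much larger than $\theta$.

Now subtract from $Y$ an independent positive semidefinite (PSD) random matrix $W_1$ of rank somewhat less than $\theta^2$. The top eigenvector is still unrelated to $\bw$. However, $W_1$ can be chosen so that, in a suitable stream, an algorithm with subquadratic memory cannot distinguish
\[
\theta\bw\bw^\top+G-W_1\qquad\text{from}\qquad\theta\bw\bw^\top-W_0,
\]
up to a small common perturbation. Here $W_0$ is another PSD random matrix, with $\bw^\top W_0\bw\ll\theta$. The top eigenvector of the second matrix \emph{is} close to $\bw$. A correct algorithm must therefore return $\bw$ on the second matrix, and hence also on the first. In other words, an eigenvector algorithm with little memory is forced to solve a hard problem.

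\subsection{Main Results and Contributions}

All matrices are real, so that $M^*=M^\top$. We write $\|\cdot\|$ for the operator norm and $[n]:=\{1,\dots,n\}$. For a symmetric $A$, let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues, $\bu_1,\bu_2,\dots$ its orthonormal eigenvectors, and $g:=\lambda_1-\lambda_2$ its gap. Put $\dist(\bx,\by):=\min_\pm\|\bx\pm\by\|_2$.

\begin{definition}\label{def:class}
The class $\Cl$ consists of the nonzero PSD matrices $A\in\R^{N\times N}$ such that
\begin{enumerate}
\item $g\ge\epsilon\|A\|_F$, and
\item some $s$-sparse unit vector $\bw$ satisfies $\bw^\top A\bw\ge\lambda_1-\eta^2g$.
\end{enumerate}
An algorithm \emph{solves} the class if, for each input $A$ in it, its output $\bx$ satisfies $\dist(\bx,\bu_1)\le1/10$ with probability at least $2/3$.
\end{definition}

Every unit vector has $\bx^\top A\bx\le\lambda_1-g(1-\langle\bx,\bu_1\rangle^2)$, and so
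\begin{equation}\label{eq:rayleigh}
\dist(\bx,\bu_1)^2\le2(\lambda_1-\bx^\top A\bx)/g.
\end{equation}
Thus condition 2 gives $\dist(\bw,\bu_1)\le\sqrt2\eta$. Conversely, if $g\ge\lambda_1/2$, then condition 2 holds whenever $\bu_1$ is within $\eta/\sqrt2$ of an $s$-sparse vector.

A \emph{row-by-row stream} lists each entry of $A$ once, in row-major order. A \emph{turnstile stream} lists at most $N^3$ additive updates to entries. The listed values are integers of magnitude at most $N^2$. The \emph{memory} of an algorithm is the largest number of bits it retains after any stream item. We do not charge for the position in the stream, read-only random bits, or scratch space. These conventions strengthen the lower bounds. An algorithm is \emph{efficient} if its total running time is polynomial in $N$.

Our first theorem supplies the benchmarks. It is assembled from known ideas in Section~\ref{sec:alg}.

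\begin{theorem}\label{thm:bench}
There is an absolute constant $\eta_0\in(0,1/10]$ such that the following hold for $N\ge2$, $s\in[N]$, $\epsilon\in[1/N,1]$ and $\eta\in[0,\eta_0]$.
\begin{enumerate}
\item[(i)] With unlimited time, $\Cl$ can be solved with $\mathcal O(s\epsilon^{-2}\log^2N)$ bits of memory.
\item[(ii)] It can be solved efficiently with $\min\{s^2\epsilon^{-2},(s+\epsilon^{-2})^2\}\cdot{\rm polylog}(N)$ bits. The second bound is attained by a Gaussian $MAM^*$ sketch.
\item[(iii)] If $s\ge3$, $\epsilon\le1/20$ and $N\ge s/\epsilon^2$, then every algorithm solving it on row-by-row streams needs $\Omega(s/\epsilon^2)$ bits.
\end{enumerate}
The algorithms in (i) and (ii) work for both kinds of streams and have $s$-sparse outputs.
\end{theorem}

If ${\rm P}={\rm NP}$, the search used in (i) can be done efficiently. Some hardness assumption is therefore needed to separate (i) from (ii). We use the following standard one (see, e.g., \cite{BR,BBH}).

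\begin{conjecture}[Planted clique]\label{conj:pc}
Fix $\delta\in(0,1/2)$. No randomized polynomial-time test distinguishes, with advantage at least $1/2$ for all large $n$, between $G(n,1/2)$ and the same graph with a clique planted on $\lceil n^{1/2-\delta}\rceil$ uniformly random vertices.
\end{conjecture}

For the lower bounds, fix a rational $a\in(0,2]$, an integer $\nu\ge2$, and constants $\zeta\in(0,1)$ and $\eta\in(0,1/10]$. For an integer $q\to\infty$ set
\begin{equation}\label{eq:regime}
\epsilon=1/q,\qquad s=\lceil q^a\rceil,\qquad N=q^\nu,\qquad c=\big\lfloor q^{2+2\min\{a,1\}-\zeta}\big\rfloor.
\end{equation}
Thus $c\sim\epsilon^\zeta\min\{s^2/\epsilon^2,1/\epsilon^4\}$. The following is our main result.

\begin{theorem}\label{thm:main}
Assume Conjecture~\ref{conj:pc}. With the parameters \eqref{eq:regime}, no efficient algorithm with $c$ bits of memory solves $\Cl$ on row-by-row streams for all large $q$. This remains true if the input is also promised to have rank at most $1/\epsilon^2$ and $g\ge\epsilon^\zeta\lambda_1$.
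\end{theorem}

The output in Theorem~\ref{thm:main} is not required to be sparse. For $\nu\ge4$ and $\eta\le\eta_0$, the two theorems determine the optimal memory up to factors $\epsilon^{\pm o(1)}$:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c}
 & $s\le1/\epsilon$ & $1/\epsilon\le s\le1/\epsilon^2$\\\hline
Unlimited time & $s/\epsilon^2$ & $s/\epsilon^2$\\
Polynomial time, under Conjecture~\ref{conj:pc} & $s^2/\epsilon^2$ & $1/\epsilon^4$
\end{tabular}
\end{center}
The two rows meet at $s=1/\epsilon^2$ and are farthest apart at $s=1/\epsilon$. Taking $a=1$ and $\nu=2$ gives the comparison of $N^{3/2+o(1)}$ with $N^{2-o(1)}$ stated in the abstract.

The matrices used for Theorem~\ref{thm:main} have a slowly vanishing relative gap, whereas \cite{MAM} assumes that $\lambda_2/\lambda_1$ is a small constant. For turnstile streams, which every linear sketch can process, the same bound persists in that setting under a different assumption. Mao and Wein \cite{MW} conjecture, with low-degree evidence, that a vector of density $\rho$ planted in a random $r$-dimensional subspace of $\R^n$ cannot be recovered efficiently when $r\rho\gg\sqrt n$. We use a constant-accuracy form of their conjecture.

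\begin{conjecture}[Planted sparse vector]\label{conj:psv}
Fix $\delta\in(0,1/10)$ and let $r=\lceil n^{1-\delta}\rceil$. Let $\bv\in\R^n$ be the normalization of a vector whose entries are independently standard normal with probability $n^{-1/2+2\delta}$ and zero otherwise. Let $\bz_1,\dots,\bz_r$ be standard Gaussian vectors and $O$ a uniformly random orthogonal matrix, all independent. Given
$V=[\bv,\bz_1/\sqrt n,\dots,\bz_r/\sqrt n]\,O$,
no randomized polynomial-time algorithm finds $\bx$ with $\dist(\bx,\bv)\le1/4$ with probability at least $1/2$ for all large $n$.
\end{conjecture}

\begin{theorem}\label{thm:ratio}
Assume Conjecture~\ref{conj:psv}. With the parameters \eqref{eq:regime}, no efficient algorithm with $c$ bits of memory solves $\Cl$ on turnstile streams for all large $q$. This remains true if the input is also promised to have rank at most $1/\epsilon^2$ and $\lambda_2\le\eta^2\lambda_1$.
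\end{theorem}

For matrices of rank $r\ge s$ with a dominant top eigenvalue, the comparison is thus between about $sr$ bits with unlimited time and about $\min\{s^2r,r^2\}$ bits in polynomial time.

\subsubsection{The General Proof Framework}

Both lower bounds are proven in three steps. Section~\ref{sec:prelim} constructs paths of random matrices along which the expectation of a smooth function changes only through its derivatives of a high order $t$. Section~\ref{sec:stream} shows that these derivatives are small for the acceptance probability of a small-memory algorithm. After the benchmarks are established in Section~\ref{sec:alg}, Section~\ref{sec:proofs} chooses paths that lead from a valid eigenvector problem to a hard planted problem. The reductions are unconditional, and the conjectures enter only in the last line of each proof.

\section{Random Matrix Preliminaries}\label{sec:prelim}

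Let $\Sym_n$ be the space of symmetric $n\times n$ matrices with the Frobenius inner product. A \emph{standard Gaussian} $G\in\Sym_n$ has independent centered normal entries on and above the diagonal, of variance $1$ on the diagonal and $1/2$ off it. We use two standard consequences of Gaussian concentration. First, $\|G\|\le2\sqrt n$ except with probability $e^{-\Omega(n)}$. Second, an $n\times\ell$ matrix of independent standard normals has norm at most $\sqrt n+\sqrt\ell+x$ except with probability $e^{-x^2/2}$ (see, e.g., \cite[Chapter 9]{FR}).

\begin{definition}[Balanced path]
Let $t\ge3$. A \emph{balanced path of order $t$} consists of $C^1$ functions $\gamma:[0,1]\to[0,\infty)$ and $d_1,\dots,d_\ell:[0,1]\to\R$ such that
\[
\gamma+2\sum_jd_j^2\qquad\text{and}\qquad\sum_jd_j^p\quad(1\le p<t,\ p\ne2)
\]
are constant. Its \emph{height} is $h:=\max_{j,\omega}\max\{|d_j(\omega)|,|d_j'(\omega)|\}$. Its random matrices are
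\[
Z_\omega:=\sqrt{\gamma(\omega)}\,G+\sum_{j=1}^\ell d_j(\omega)\bz_j\bz_j^\top,\qquad\omega\in[0,1],
\]
where $G\in\Sym_n$ and $\bz_1,\dots,\bz_\ell\in\R^n$ are independent standard Gaussians.
\end{definition}

The next lemma lets us offset any small change in the power sums using weights of one sign.

\begin{lemma}\label{lem:weights}
For each $t\ge3$ there is a rational $\kappa_t>0$ with the following property. For every $C^1$ map $f:[0,1]\to[-\kappa_t,\kappa_t]^{t-1}$ there is a $C^1$ map $y:[0,1]\to(0,1)^{t-1}$ such that $f_p+\sum_{l=1}^{t-1}y_l^p$ is constant for each $p\in[t-1]$.
\end{lemma}

\begin{proof}
Let $F(y):=(\sum_ly_l^p)_{p\in[t-1]}$ and $y^*:=(1/t,\dots,(t-1)/t)$. The Jacobian of $F$ at $y^*$ is a Vandermonde matrix with rescaled rows, and is invertible. So $F$ has a smooth local inverse with values in $(0,1)^{t-1}$. For small $\kappa_t$ we can take $y(\omega):=F^{-1}(F(y^*)-f(\omega))$.
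\end{proof}

For functions on $\Sym_n$, let $\nabla_{ik}$ be the derivative in the direction $(\be_i\be_k^\top+\be_k\be_i^\top)/2$. These operators commute and form a symmetric matrix $\nabla$. We write $\nabla^p$ for its $p$th \emph{matrix power}. That is, $\nabla^p\psi$ is the matrix-valued function with entries
\[
(\nabla^p\psi)_{i_0i_p}=\sum_{i_1,\dots,i_{p-1}}\nabla_{i_0i_1}\nabla_{i_1i_2}\cdots\nabla_{i_{p-1}i_p}\psi.
\]
Note that $\tr\nabla^2$ is the Laplacian of $\Sym_n$.

\begin{lemma}\label{lem:path}
Let $\psi:\Sym_n\to\R$ be bounded and smooth, with bounded derivatives of each order. Suppose that $|\bz^\top\nabla^t\psi(Z)\bz|\le\Gamma\|\bz\|_2^2$ for all $Z$ and $\bz$. Then every balanced path of order $t$ and height $h$ satisfies
\[
|\E\psi(Z_1)-\E\psi(Z_0)|\le\ell n(2h)^t\,\Gamma.
\]
\end{lemma}

\begin{proof}
Fix $\omega$, and put $\alpha_{j,p}:=\E[\bz_j^\top\nabla^p\psi(Z_\omega)\bz_j]$ and $\beta_p:=\E[\tr\nabla^p\psi(Z_\omega)]$. For a smooth $\phi$, the derivative of $\phi(Z_\omega)$ with respect to $(\bz_j)_i$ is $2d_j\sum_k(\bz_j)_k\nabla_{ik}\phi(Z_\omega)$. Gaussian integration by parts in the left factor $\bz_j$ of $\alpha_{j,p}$ therefore gives
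\[
\alpha_{j,p}=\beta_p+2d_j\alpha_{j,p+1}.
\]
By the heat equation, the chain rule, and $t-1$ uses of this identity,
\begin{align*}
\frac{d}{d\omega}\E\psi(Z_\omega)&=\frac{\gamma'}2\beta_2+\sum_jd_j'\alpha_{j,1}\\
&=\frac{\gamma'}2\beta_2+\sum_{p=1}^{t-1}\frac{2^{p-1}}p\Big(\sum_jd_j^p\Big)'\beta_p+\sum_jd_j'(2d_j)^{t-1}\alpha_{j,t}.
\end{align*}
The total coefficient of each $\beta_p$ vanishes because the path is balanced. Since $|\alpha_{j,t}|\le n\Gamma$, integrating over $\omega$ proves the claim.
\end{proof}

We will verify the conditions of Definition~\ref{def:class} using the following observation.

\begin{lemma}\label{lem:gap}
Let $\bw$ be a unit vector and $\alpha>0$. If $A\preceq\alpha\bw\bw^\top+(\mu+\xi)I$ and $\bw^\top A\bw\ge\mu+\alpha-\xi$, then
\[
\lambda_2\le\mu+\xi,\qquad g\ge\alpha-2\xi,\qquad\bw^\top A\bw\ge\lambda_1-2\xi.
\]
\end{lemma}

\begin{proof}
By monotonicity of eigenvalues, $\lambda_1\le\mu+\alpha+\xi$ and $\lambda_2\le\mu+\xi$. Also $\lambda_1\ge\bw^\top A\bw$.
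\end{proof}

\section{Comparing the Two Ends of a Balanced Path. Can One Pass Tell Them Apart?}\label{sec:stream}

Let $\Sym_n^B$ be the space of block diagonal matrices with $B$ blocks in $\Sym_n$. We write $X^b$ for block $b$ of $X$. The map $\iota_b$ places a matrix, or a vector, in block $b$ and puts zeros elsewhere.

Fix $P,\tau>0$, a matrix $S\in\Sym_n$, and a balanced path of order $t$. Let $X_1/P,\dots,X_t/P$ and $G_1,\dots,G_t$ be standard Gaussians in $\Sym_n^B$, and let $b$ be uniform in $[B]$. All of these are independent of each other and of $Z_\omega$. Define
\begin{equation}\label{eq:shares}
X_{t+1}:=\iota_b(S+Z_\omega)+\sum_{i=1}^t(\tau G_i-X_i),
\end{equation}
so that
\begin{equation}\label{eq:sum}
\Sigma:=\sum_{i=1}^{t+1}X_i=\iota_b(S+Z_\omega)+\tau\sum_{i=1}^tG_i.
\end{equation}
We call this \emph{experiment $\omega$}. A deterministic algorithm with $c$ bits of memory that reads $X_1,\dots,X_t$ in order passes through states $\sigma_i=F_i(\sigma_{i-1},X_i)\in\{0,1\}^c$, with $\sigma_0$ fixed. The maps $F_i$ may be arbitrary measurable functions.

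\begin{theorem}\label{thm:compare}
Let $\varphi(\sigma_t,X_{t+1},b)\in[0,1]$ be measurable, and let $\pi_\omega$ be its expectation in experiment $\omega$. Put $\Delta:=n^2\tau^2/P^2+2tc/B$. Then, for every $L\ge1$,
\[
|\pi_1-\pi_0|\le\frac tL+\ell n\left(\frac{2h(L\Delta)^{1/4}}\tau\right)^t.
\]
\end{theorem}

We will use the theorem with the following parameters.

\begin{corollary}\label{cor:compare}
Fix $\delta\in(0,1/400]$ and set
\begin{equation}\label{eq:params}
t:=\lceil3/\delta\rceil,\qquad L:=n^\delta,\qquad\tau:=L^{-3},\qquad P:=L^{12}.
\end{equation}
If $c\le Bn^2/L^{30}$, $\ell\le n$ and $h=\mathcal O(L^3/\sqrt n)$, then $|\pi_1-\pi_0|\le t/L+1/n$ for all large $n$. The same holds for randomized algorithms.
\end{corollary}

\begin{proof}
Here $\Delta\le(2t+1)n^2/L^{30}$, so the expression in parentheses is $\mathcal O(L^{-5/4})$. It is at most $1/L$ for large $n$, and $n^2L^{-t}\le1/n$. For a randomized algorithm, fix its random bits and then average over them.
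\end{proof}

\subsection{Proof of Theorem~\ref{thm:compare}}

Write $\sigma:=(\sigma_1,\dots,\sigma_t)$ and $U_i:=\tau G_i-X_i$. The event that $\sigma$ takes a given value is an intersection of $t$ events, the $i$th of which involves only $X_i$. Hence, given $\sigma$, the matrices $X_1,\dots,X_t,G_1,\dots,G_t$ are still independent, and the $G_i$ are still standard Gaussians. Define
\[
T_i:=\E[G_i\mid U_i,\sigma].
\]
The $T_i$ are also independent given $\sigma$.

\paragraph{Step 1: The $T_i$ are small in most blocks.}
A probability distribution with mean ${\bf m}$ has relative entropy at least $\|{\bf m}\|_2^2/2$ with respect to the standard Gaussian. This follows from the variational formula for relative entropy, applied to the function $\langle{\bf m},\cdot\rangle$. Apply it to the law of $G_i$ given $(U_i,\sigma)$. In terms of mutual information $\mathsf I$ and entropy $\mathsf H$, we obtain
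\begin{align*}
\E\|T_i\|_F^2&\le2\,\mathsf I(G_i;U_i,\sigma)\le2\,\mathsf I(G_i;U_i)+2\,\mathsf H(\sigma)\\
&\le\dim(\Sym_n^B)\ln(1+\tau^2/P^2)+2tc\ln2\le B\Delta.
\end{align*}
The index $b$ is uniform and independent of $(\sigma,T_1,\dots,T_t)$. By Markov's inequality and a union bound, with probability at least $1-t/L$ the pair $(\sigma,b)$ satisfies
\begin{equation}\label{eq:good}
\E\big[\|T_i^b\|_F^2\,\big|\,\sigma,b\big]\le L\Delta\qquad\text{for all }i\in[t].
\end{equation}
The law of $(\sigma,b)$ does not depend on $\omega$. The pairs violating \eqref{eq:good} thus contribute at most $t/L$ to $|\pi_1-\pi_0|$. Fix a pair satisfying \eqref{eq:good}. All remaining expectations are conditional on it.

\paragraph{Step 2: A bound for the tensor square.}
Let $J_i$ be the second moment operator of $T_i^b$ on $\Sym_n$. For $\Xi\in\Sym_n$, Jensen's inequality gives
\[
\E\langle\Xi,T_i^b\rangle^2\le\E\langle\Xi,G_i^b\rangle^2=\|\Xi\|_F^2.
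\]
So $0\preceq J_i\preceq I$, while $\tr J_i\le L\Delta$ by \eqref{eq:good}. If $T'$ is an independent copy of $T_i^b$, then the Kronecker square satisfies
\begin{equation}\label{eq:tensor}
\big\|\E[T_i^b\otimes T_i^b]\big\|^2\le\big\|\E[T_i^b\otimes T_i^b]\big\|_F^2=\E\langle T_i^b,T'\rangle^2=\tr J_i^2\le L\Delta.
\end{equation}

\paragraph{Step 3: One derivative for each $G_i$.}
For $Z\in\Sym_n$ set
\[
\varphi_Z:=\varphi\Big(\sigma_t,\ \iota_b(S+Z)+\sum_{i=1}^tU_i,\ b\Big),\qquad\psi(Z):=\E\varphi_Z.
\]
The function $\psi$ is the convolution of a bounded function with a Gaussian density, so all of its derivatives are bounded. For bounded measurable $\phi$ one has $\nabla_{jk}\E\phi(Z+\tau G)=\tau^{-1}\E[G_{jk}\phi(Z+\tau G)]$. Using this once for each of $G_1^b,\dots,G_t^b$ yields
\[
\nabla^t\psi(Z)=\tau^{-t}\,\E[\varphi_Z\,G_1^b\cdots G_t^b]=\tau^{-t}\,\E[\varphi_Z\,T_1^b\cdots T_t^b].
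\]
The second equality holds because $\varphi_Z$ is a function of $(U_1,\dots,U_t)$ and the pairs $(U_i,G_i)$ are independent. By Cauchy--Schwarz, independence and \eqref{eq:tensor}, every fixed $\bz$ satisfies
\begin{align*}
\tau^{2t}\,|\bz^\top\nabla^t\psi(Z)\bz|^2&\le\E(\bz^\top T_1^b\cdots T_t^b\bz)^2\\
&=(\bz\otimes\bz)^\top\Big(\prod_{i=1}^t\E[T_i^b\otimes T_i^b]\Big)(\bz\otimes\bz)\le(L\Delta)^{t/2}\|\bz\|_2^4.
\end{align*}
Since $Z_\omega$ is independent of $(\sigma,b,U_1,\dots,U_t)$, the conditional expectation of $\varphi$ in experiment $\omega$ is $\E\psi(Z_\omega)$. Lemma~\ref{lem:path} with $\Gamma=\tau^{-t}(L\Delta)^{t/4}$ completes the proof.\qed

\section{One-Pass Algorithms That Match the Lower Bounds}\label{sec:alg}

This section proves Theorem~\ref{thm:bench}. Since the classes grow with $\eta$, we may take $\eta=\eta_0$ in parts (i) and (ii). Each algorithm below has error at most an absolute constant times $\eta$, and this determines $\eta_0$. Each stores a linear sketch whose counters have $\mathcal O(\log N)$ bits. Throughout, $\bw$ is the vector from Definition~\ref{def:class}.

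\subsection{An Exhaustive Search Algorithm}

We follow the net argument of \cite{WY}. Normalized grid vectors give a net $\mathcal N$ of the $s$-sparse unit vectors, with radius $\epsilon\eta^2/2$ and $\log|\mathcal N|=\mathcal O(s\log N)$. If $\Xi$ is a matrix of four-wise independent signs, then $\langle A,\Xi\rangle\langle\bx\bx^\top,\Xi\rangle$ has mean $\bx^\top A\bx$ and variance at most $2\|A\|_F^2$ for every unit $\bx$, as in \cite{AMS}. Store $\mathcal O(\epsilon^{-2}\eta^{-4}\log|\mathcal N|)$ independent counters $\langle A,\Xi\rangle$. With probability at least $2/3$, medians of means estimate $\bx^\top A\bx$ to within $\epsilon\eta^2\|A\|_F\le\eta^2g$ for all $\bx\in\mathcal N$.

The net point nearest to $\bw$ has value at least $\lambda_1-2\eta^2g$. So the point with the largest estimate has value at least $\lambda_1-4\eta^2g$, and its error is at most $\sqrt8\eta$ by \eqref{eq:rayleigh}. This proves (i). The random seeds and the search also fit in $\mathcal O(s\epsilon^{-2}\log^2N)$ bits, so our separation does not depend on free randomness or scratch space.

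\subsection{An Efficient Algorithm for Small Sparsity}

CountSketch \cite{CCF} with $\mathcal O(\beta^{-2}\log N)$ counters gives, with probability at least $2/3$, a matrix $\widehat A$ whose entries all lie within $\beta\|A\|_F$ of those of $A$. Take $\beta=\epsilon\eta^2/s$. Following \cite{dAsp,Vu}, solve the semidefinite program
\[
\text{maximize }\langle\widehat A,X\rangle\quad\text{subject to}\quad X\succeq0,\quad\tr X=1,\quad\sum_{i,j}|X_{ij}|\le s
\]
to accuracy $\epsilon\eta^2$. This is at most $\eta^2g$ because $A$ is a nonzero integer matrix. The matrix $\bw\bw^\top$ is feasible, and $|\langle\widehat A-A,X\rangle|\le\eta^2g$ for every feasible $X$. The solution therefore satisfies
\[
\lambda_1-4\eta^2g\le\langle A,X\rangle\le\lambda_1-g(1-\bu_1^\top X\bu_1).
\]
Hence $\bu_1^\top X\bu_1\ge1-4\eta^2$, and the second eigenvalue of $X$ is at most $4\eta^2$. The top eigenvector $\by$ of $X$ then has $\langle\by,\bu_1\rangle^2\ge1-8\eta^2$. Keeping the $s$ largest entries of $\by$ moves it by at most $\dist(\by,\bw)=\mathcal O(\eta)$. This proves the first bound in (ii).

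\subsection{The $MAM^*$ Algorithm}

We run the method of \cite{MAM} with an $m\times N$ matrix $M$ of independent centered normals of variance $1/m$, where $m=\lceil C(\epsilon^{-2}\eta^{-4}\log^2N+s\log N)\rceil$ for a large constant $C$. As observed in \cite{SW}, the sketch shifts eigenvalues by about $\tr A/m$. This shift does not affect the eigenvector. Each of the five random events used below has probability at least $0.99$.

The matrix $A':=A-g\bu_1\bu_1^\top$ has eigenvalues $\lambda_1'=\lambda_2$ and $\lambda_j'=\lambda_j$ for $j\ge2$. Put $\lambda'_{N+1}:=0$ and $M_j:=M[\bu_1,\dots,\bu_j]$. The Gaussian norm bound gives $\|M_j\|^2\le1+j/m+\mathcal O(\sqrt{j\log N/m})$ for all $j$ simultaneously. We have $MA'M^\top=\sum_j(\lambda_j'-\lambda_{j+1}')M_jM_j^\top$. Summation by parts and $\sum_j\lambda_j'/\sqrt j\le\|A\|_F\sqrt{1+\ln N}$ now give
\[
\|MA'M^\top\|\le\lambda_2+\frac{\tr A}m+\mathcal O\Big(\frac{\|A\|_F\log N}{\sqrt m}\Big).
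\]
The Rayleigh quotient of $MAM^\top$ at $M\bu_1$ equals $\lambda_1\|M\bu_1\|_2^2+\frac1m\sum_{j\ge2}\lambda_j\xi_j^2$, with independent standard normals $\xi_j$. By Chebyshev's inequality it is at least $\lambda_1+\tr A/m-\mathcal O(\|A\|_F/\sqrt m)$. Subtracting the two estimates, the top eigenvector $\widetilde\bu_1$ of $MAM^\top$ satisfies
\[
g\langle\widetilde\bu_1,M\bu_1\rangle^2\ge g-\mathcal O\big(\|A\|_F\log N/\sqrt m\big)\ge(1-\eta^2)g.
\]
Also $\|M\bu_1\|_2^2\le1+\eta^2$ and $\dist(M\bu_1,M\bw)\le2\sqrt2\eta$. Therefore $\dist(\widetilde\bu_1,M\bw)\le(\sqrt3+2\sqrt2)\eta$.

Finally, $M$ has restricted isometry constant at most $0.1$ at order $4s$ \cite[Chapter 9]{FR}. For such a matrix and $s$-sparse $\bw$, CoSaMP \cite[Theorem A]{NT} maps $M\bw+\be$ in polynomial time to an $s$-sparse vector within $\mathcal O(\eta+\|\be\|_2)$ of $\bw$. Applying it to $\widetilde\bu_1$ gives error $\mathcal O(\eta)$. Rounding $M$ to $\mathcal O(\log N)$ bits per entry preserves these estimates up to constants. This completes (ii).

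\subsection{Optimality of Exhaustive Search}

Put $p:=\lfloor\sqrt{s-2}\rfloor$ and $B:=\lfloor1/(400\epsilon^2)\rfloor$. Take $B$ disjoint groups of $p^2+2$ coordinates. Group $j$ carries a unit vector $\bw_j$ with $p^2$ entries $\pm1/p$ and two further coordinate vectors $\be_j,\bff_j$. Order the coordinates so that the $\bff_j$ come last. For $b\in[B]$ let
\[
A:=\bff_b\bff_b^\top+\sum_{j=1}^B\Big[(\bw_j+\be_j)(\bw_j+\be_j)^\top+(\be_j+\bff_j)(\be_j+\bff_j)^\top\Big].
\]
Each group $j\ne b$ has nonzero eigenvalues $3$ and $1$. In the basis $(\bw_b,\be_b,\bff_b)$, group $b$ is
$\left(\begin{smallmatrix}1&1&0\\1&2&1\\0&1&2\end{smallmatrix}\right)$.
Its eigenvalues are $2+2\cos(2\pi i/7)$ for $i=1,2,3$, and its top eigenvector is approximately $(0.328,0.737,0.591)$. Thus $g>0.24$, $\|A\|_F^2=10B+3$, and $\bu_1$ is $s$-sparse. The integer matrix $p^2A$ belongs to $\mathcal C(N,s,\epsilon,0)$.

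Suppose $\dist(\bx,\bu_1)\le1/10$. The coordinate $\be_b$ fixes the global sign, and then $\bx$ has the wrong sign on at most a fraction $(0.1/0.327)^2<0.1$ of the entries of $\bw_b$. The rows preceding the $\bff_j$ do not depend on $b$, and the remaining rows do not depend on the $\bw_j$. The memory state between them therefore allows a uniformly chosen one of $Bp^2$ random bits to be predicted with probability at least $0.6$. By the one-way lower bound for the index problem \cite{KNR}, this state has $\Omega(Bp^2)=\Omega(s/\epsilon^2)$ bits. This proves (iii).\qed

\section{Proofs of Main Results}\label{sec:proofs}

In both proofs we suppose that an algorithm $\mathcal A$ of the excluded kind exists. By aborting it when necessary, we may assume that it respects its time and memory bounds on all streams, including those outside the promise.

Put $a':=\min\{a,1\}$, fix a rational $\delta\in(0,\zeta/400]$, and adopt \eqref{eq:params}. Let $R:=t+1$. Given a planted problem of size $n$, we run $\mathcal A$ with the parameters \eqref{eq:regime}, where
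\[
q:=\big\lceil(\sqrt nL^{32})^{1/a'}\big\rceil,\qquad B:=\big\lfloor q^2/(nL^{64})\big\rfloor\ge1.
\]
Then $N$ and $B$ are polynomial in $n$. Below, $n$ is large and implied constants may depend on the fixed parameters. We have
\begin{equation}\label{eq:sizes}
\min\{s,q\}\ge\sqrt nL^{32},\qquad\sqrt{nB}\le q/L^{32},\qquad RnB\le q^2\le N.
\end{equation}
Since $q^{2a'}\le4nL^{64}$ and $L\le q^{2\delta}$,
\[
\frac{Bn^2}{L^{30}}\ge\frac{q^2n}{2L^{94}}\ge\frac{q^{2+2a'}}{8L^{158}}\ge\frac18q^{2+2a'-316\delta}\ge c.
\]
So the memory condition of Corollary~\ref{cor:compare} holds.

To \emph{feed} a symmetric real matrix to $\mathcal A$, we pad it with zeros to size $N\times N$, multiply by $N$, round its entries to the nearest integers, clip them to $[-N^2,N^2]$, and list them row by row. If nothing is clipped, the matrix fed, divided by $N$, differs from the padded original by at most $1/2$ in operator norm. We describe the reductions with exact Gaussians. Polynomially many bits of precision suffice, since every random entry has a bounded density and is unlikely to be near a rounding boundary. The values $y_l(1)$ used below are fixed algebraic numbers.

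\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Step 1: From a graph to a Gaussian matrix.}
We use a rejection kernel and Gaussian cloning, as in \cite{MaWu,BBH}. Let $k:=\lceil\sqrt n/L\rceil$ and $\theta:=k/L$. If there is a planted clique $K$, put
\[
\bw:={\bf 1}_K/\sqrt k,\qquad S:=\theta\bw\bw^\top-L^{-1}\diag({\bf 1}_K).
\]
Otherwise put $S:=0$. Let $\phi_0$ and $\phi_1$ be the normal densities of variance $1/2$ with means $0$ and $\sqrt2/L$. Replace each edge by a sample from $\phi_1$, and each non-edge by a sample from the density proportional to $(2\phi_0-\phi_1)_+$. The latter is obtained by rejection sampling from $\phi_0$. Fill the diagonal with standard normals.

We have $\phi_1(x)>2\phi_0(x)$ only if $x>L/5$, so the negative part of $2\phi_0-\phi_1$ has mass $e^{-\Omega(L^2)}$. Hence the resulting matrix is within $o(1)$ in total variation of $\sqrt2S$ plus a standard Gaussian, and we may treat it as such. Add and subtract one fresh standard Gaussian and divide by $\sqrt2$. This gives
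\[
Y=S+G,\qquad Y'=S+G',
\]
where $G$ and $G'$ are independent standard Gaussians.

\paragraph{Step 2: The path.}
Apply Lemma~\ref{lem:weights} with $f_2(\omega)=\kappa_t\omega$ and $f_p=0$ for $p\ne2$. Let $r:=\lceil n/L^6\rceil$. Take $\gamma(\omega):=\omega$ and, for each $l\in[t-1]$, take $r$ weights equal to
\[
-\,y_l(\omega)/\sqrt{2\kappa_tr}.
\]
Then $\gamma+2\sum_jd_j^2=\omega+\kappa_t^{-1}\sum_ly_l^2$ is constant, as are the other power sums of order less than $t$. The path is balanced, with $\ell=(t-1)r\le n$ and $h=\mathcal O(L^3/\sqrt n)$. Moreover $Z_0\preceq0$, and $S+Z_1=Y+\sum_jd_j(1)\bz_j\bz_j^\top$ can be sampled from $Y$.

\paragraph{Step 3: The stream.}
Form $X_1,\dots,X_R$ as in \eqref{eq:shares}. Let $E:=R^{-1/2}{\bf 1}_R\otimes I_{nB}$, which has orthonormal columns. With $\Lambda:=\sqrt nL^{13}$ and $Q:=\sqrt nL^{29}$, define
\[
D:=\diag(X_1,\dots,X_R),\qquad H:=D+QEE^\top+2\Lambda I.
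\]
The large term $QEE^\top$ keeps the leading eigenvectors near the range of $E$, and the compression of $D$ to this range is $E^\top DE=\Sigma/R$. The $i$th group of $nB$ rows of $H$ depends only on $X_i$. So when $H$ is fed to $\mathcal A$, the states between these groups have the form required in Section~\ref{sec:stream}.

Let $\bx$ consist of the first $RnB$ coordinates of the output, and let $\bar\bx\in\R^n$ be block $b$ of $E^\top\bx$. The reduction carries out experiment $1$. Experiment $0$ is used only in the analysis.

\paragraph{Step 4: Experiment $0$ gives a valid input.}
Fix a planted clique $K$. With probability $1-o(1)$ we have $\|G_i\|\le2\sqrt n$ and $\|X_i\|\le2P\sqrt n$ for all $i\le t$, and also
\[
\|Z_0\|=\mathcal O(hn)=\mathcal O(\sqrt nL^3),\qquad|\bw^\top Z_0\bw|\le h\sum_j\langle\bz_j,\bw\rangle^2=\mathcal O(h\ell)=\mathcal O(\sqrt n/L^3).
\]
On this event $\|D\|\le\Lambda$. Put $\bw_b:=\iota_b(\bw)$ and $\widetilde\bw:=E\bw_b$. From \eqref{eq:sum}, $Z_0\preceq0$ and $S\preceq\theta\bw\bw^\top$ we get
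\[
\Sigma\preceq\theta\bw_b\bw_b^\top+\mathcal O(\sqrt n/L^3)I,\qquad\bw_b^\top\Sigma\bw_b\ge\theta-\mathcal O(\sqrt n/L^3).
\]
Write any unit vector as $\bz=E\by+\bz_\perp$ with $E^\top\bz_\perp=0$. With $\mu:=Q+2\Lambda$,
\[
\bz^\top H\bz-\mu\le\frac{\by^\top\Sigma\by}R+3\Lambda\|\bz_\perp\|_2-Q\|\bz_\perp\|_2^2\le\frac{\by^\top\Sigma\by}R+\frac{9\Lambda^2}{4Q}.
\]
Here $\Lambda^2/Q=\sqrt n/L^3$ and $\langle\by,\bw_b\rangle=\langle\bz,\widetilde\bw\rangle$. In addition, $\widetilde\bw^\top H\widetilde\bw=\mu+\bw_b^\top\Sigma\bw_b/R$.

We have $\Lambda I\preceq H\preceq(Q+3\Lambda)I$ and $Q+3\Lambda\le N$. So nothing is clipped, and rounding preserves positive semidefiniteness. Let $A$ be the matrix fed, divided by $N$. The estimates above show that $A$ satisfies the hypotheses of Lemma~\ref{lem:gap} with the zero-padded vector $\widetilde\bw$, $\alpha=\theta/R$ and $\xi=\mathcal O(\sqrt n/L^3)$. Since $\theta\ge\sqrt n/L^2$, we have $\xi=o(\theta)$. Consequently
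\[
g\ge\frac\theta{2R},\qquad\widetilde\bw^\top A\widetilde\bw\ge\lambda_1-\eta^2g,\qquad\lambda_1\le2Q\le4RL^{31}g\le q^\zeta g.
\]
By \eqref{eq:sizes}, $\widetilde\bw$ has $Rk\le s$ nonzero entries, $A$ has rank at most $RnB\le1/\epsilon^2$, and
\[
\|A\|_F\le\lambda_1\sqrt{RnB}\le4R^{3/2}qg/L\le g/\epsilon.
\]
All promises of the theorem hold, and they are invariant under scaling. With probability at least $2/3$ the output is therefore within $1/10+\sqrt2\eta<1/4$ of $\pm\widetilde\bw$. The linear map from the output to $\bar\bx$ is a contraction which sends $\widetilde\bw$ to $\bw$. Thus, in experiment $0$,
\begin{equation}\label{eq:success}
\Pr[\dist(\bar\bx,\bw)\le1/4]\ge2/3-o(1).
\end{equation}

\paragraph{Step 5: The test.}
For fixed $K$ and fixed random bits of $\mathcal A$, the event in \eqref{eq:success} is determined by $(\sigma_t,X_{t+1},b)$. By Corollary~\ref{cor:compare}, \eqref{eq:success} holds in experiment $1$ as well. Declare that a clique is present if
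\[
\|\bar\bx\|_2\le2\qquad\text{and}\qquad\bar\bx^\top Y'\bar\bx\ge\theta/4.
\]
The vector $\bar\bx$ is independent of $G'$. Given $\bar\bx$ with $\|\bar\bx\|_2\le2$, the variable $\bar\bx^\top G'\bar\bx$ is centered normal with variance at most $16$. As $\theta\to\infty$, the test accepts $G(n,1/2)$ with probability $o(1)$. In the planted case, $\dist(\bar\bx,\bw)\le1/4$ implies $\|\bar\bx\|_2\le2$ and $\bar\bx^\top S\bar\bx\ge9\theta/16-4/L$. The test then accepts with probability at least $2/3-o(1)$. It runs in polynomial time, which contradicts Conjecture~\ref{conj:pc}.\qed

\subsection{Proof of Theorem~\ref{thm:ratio}}

Let $V$ be as in Conjecture~\ref{conj:psv}, so that $r=\lceil n/L\rceil$. With probability $1-o(1)$, the vector $\bv$ has at most $2\sqrt nL^2\le s$ nonzero entries. Fix such a $\bv$ and put $S:=\sqrt n\,\bv\bv^\top$. Then
\[
\sqrt n\,VV^\top=S+\frac1{\sqrt n}\sum_{j=1}^r\bz_j\bz_j^\top.
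\]

Fix a rational $\kappa\in(0,\eta^2/12]$ and let $C:=\lceil1/(\kappa_t\kappa^t)\rceil$. Apply Lemma~\ref{lem:weights} with $f_p(\omega)=\omega^p/(C\kappa^p)$. Take $\gamma:=0$, take $r$ weights equal to $\omega/\sqrt n$, and for each $l\in[t-1]$ take $Cr$ weights equal to $\kappa y_l(\omega)/\sqrt n$. For $p<t$,
\[
\sum_jd_j^p=Cr\kappa^pn^{-p/2}\Big(f_p+\sum_ly_l^p\Big)
\]
is constant. The path is thus balanced, with $\ell=\mathcal O(n/L)$ and $h=\mathcal O(1/\sqrt n)$. We can sample $S+Z_1$ by adding the remaining rank-one terms to $\sqrt n\,VV^\top$.

Form $X_1,\dots,X_{t+1}$ as in \eqref{eq:shares}, and feed
\[
X_1,\ \dots,\ X_t,\ X_{t+1}+3t\tau\sqrt n\,I_{nB}
\]
to $\mathcal A$ as successive additive updates. There are $RN^2\le N^3$ updates. Let $\bar\bx$ be block $b$ of the output, and let $A$ be the final matrix divided by $N$.

Consider experiment $0$, in which the first $r$ weights vanish. Since $\ell=o(n)$, with probability $1-o(1)$ we have $0\preceq Z_0\preceq2\kappa\sqrt n\,I$, all $\|G_i\|\le2\sqrt n$, and no clipping. By \eqref{eq:sum}, $A$ is then the zero-padding of $\iota_b(S+Z_0)+W$, where $0\preceq W\preceq6t\tau\sqrt n\,I$ and $W$ includes the rounding errors. So $A$ is PSD and has rank at most $nB\le1/\epsilon^2$. Lemma~\ref{lem:gap} applies with $\bw=\iota_b(\bv)$, $\alpha=\sqrt n$, $\mu=0$ and $\xi=\eta^2\sqrt n/4$. It gives
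\[
g\ge\sqrt n/2,\qquad\bw^\top A\bw\ge\lambda_1-\eta^2g,\qquad\lambda_2\le\eta^2\lambda_1.
\]
Also $\lambda_1\le2\sqrt n\le4g$, so $\|A\|_F\le4g\sqrt{nB}\le g/\epsilon$ by \eqref{eq:sizes}.

The input thus meets all promises, and $\dist(\bar\bx,\bv)\le1/10+\sqrt2\eta<1/4$ with probability at least $2/3-o(1)$. Corollary~\ref{cor:compare} transfers this to experiment $1$, which can be carried out in polynomial time from $V$. This contradicts Conjecture~\ref{conj:psv}.\qed

\section{Conclusion}

Approximating a sparse top eigenvector is easy when the matrix can be stored, and it requires little memory when time is unlimited. Under the planted clique conjecture these two properties cannot be had together. For $s\le1/\epsilon^2$, polynomial time raises the optimal one-pass memory from about $s/\epsilon^2$ to about $\min\{s^2/\epsilon^2,1/\epsilon^4\}$. Once $s\ge1/\epsilon$, no efficient one-pass method improves on the size of the Gaussian $MAM^*$ sketch by a polynomial factor in this range.

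Three questions remain. First, our hard eigenvectors are close to sparse vectors in $\ell_2$, and we do not know whether the bound holds for exactly sparse ones. Second, Theorem~\ref{thm:ratio} handles a constant eigenvalue ratio only under the planted sparse vector conjecture, and it would be useful to base it on planted clique. Third, the conditional independence used in Section~\ref{sec:stream} is specific to one pass. We do not know how many additional passes are needed to close the gap.

\end{document}
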